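\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\NN}{\underline{\mathrm{N}}}
\newcommand{\MM}{\underline{\mathrm{M}}}
\newcommand{\el}{\operatorname{el}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hoco}{\operatorname{hocolim}}
\newcommand{\Path}{\operatorname{Path}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Glob}{\mathbf{Glob}}
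\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Top}{\mathbf{Top}}
\newcommand{\Wk}{\mathbf{Wk}\omega\mathbf{Cat}}
\newcommand{\Str}{\mathbf{Str}\omega\mathbf{Cat}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title[Classifying spaces for weak $\omega$-categories]{Nerves and Classifying Spaces for Weak $\omega$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carrasco, Cegarra and Garz\'on showed that the various nerves of a bicategory have the same homotopy type. Their comparison has since been extended to tricategories and to strict $\omega$-categories. We prove it with no bound on the dimension and no strictness assumption. For every weak $\omega$-category in the sense of Batanin and Leinster, the cellular nerve, the geometric nerves defined by Street's orientals or by other systems of shapes, and a Grothendieck nerve assembled from the classifying spaces of the homs are naturally homotopy equivalent. We also extend Thomason's homotopy colimit theorem to diagrams of weak $\omega$-categories. As an application, we prove the homotopy hypothesis for Batanin--Leinster weak $\omega$-groupoids.
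\end{abstract}

\maketitle

\section{Introduction and summary}

A higher category can be turned into a space in several ways. One may record its simplex-shaped diagrams, or its globular pasting diagrams, or one may replace each hom by a space and then form a bar construction. Each procedure makes different properties visible, and these properties can be used together only once the procedures are known to agree.

Agreement was proved for $2$-categories by Bullejos and Cegarra \cite{bc}, and for bicategories by Carrasco, Cegarra and Garz\'on, whose main theorem \cite[Theorem 6.1]{ccg} compares ten nerves. The strongest extensions we know go in two directions. Cegarra and Heredia \cite{ch} keep weak compositions and reach dimension three. Ara and Maltsiniotis \cite{am} reach all dimensions, but for strict $\omega$-categories, on which a Thomason model structure has recently been obtained as well \cite{oai1}. For homotopical models of higher categories, simplicial and globular descriptions are compared by Loubaton \cite{lou}. We know of no theorem that transfers his results to higher categories defined, as bicategories are, by operations and coherence cells.

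This paper treats such structures in all dimensions. We work with the weak $\omega$-categories of Batanin \cite{bat} and Leinster \cite{lei}, which are the algebras over the initial globular operad with contraction $L$. An algebra over any contractible globular operad is an example; so are, in particular, bicategories and strict $\omega$-categories. The nerves that we consider for a weak $\omega$-category $\cC$ fit into a natural diagram
\begin{equation}\tag{A}\label{A}
\vcenter{\xymatrix{
\el\Delta_u\cC\ar[r]&\cK/\cC&\Theta_L/\cC\ar[l]&\MM\cC\ar[l]_-{\pi}\ar[r]^-{\rho}&\NN\cC.\\
&\el\Delta\cC\ar[u]}}
\end{equation}
Here $\el$ denotes the category of elements of a presheaf. The category $\Theta_L/\cC$ of pasting diagrams in $\cC$ is the category of elements of Berger's cellular nerve \cite{ber}, and we take its realization as the classifying space $\B\cC$. The \emph{geometric nerve} $\Delta\cC$ is the simplicial set of weak functors from Street's orientals to $\cC$. In $\Delta_u\cC$, the orientals are replaced by any system $u$ of aspherical shapes that gives the right homotopy type for strict $\omega$-categories. The \emph{Grothendieck nerve} $\NN\cC$ is a simplicial category which takes the place of the pseudo-simplicial nerve of a bicategory. The category $\cK/\cC$ and the simplicial category $\MM\cC$ serve to connect the others.

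Our main result, Theorem \ref{main}, is the following.

\begin{quote}\em
For every weak $\omega$-category $\cC$, each arrow in \eqref{A} realizes to a homotopy equivalence. The category of $p$-simplices of $\NN\cC$ has, naturally, the homotopy type of
\[
\bigsqcup_{x_0,\dots,x_p}\B\cC(x_0,x_1)\times\cdots\times\B\cC(x_{p-1},x_p),
\]
and $\B$ takes equivalences of weak $\omega$-categories to homotopy equivalences.
\end{quote}

For bicategories and for strict $\omega$-categories, $\B\cC$ has the homotopy type found in \cite{ccg} and \cite{am}; see Remarks \ref{rstrict} and \ref{rbicat}.

The low-dimensional proofs rest on explicit homotopies and coherence theorems, and the strict proof on the Gray tensor product. These tools are not at our disposal, and we use an induction on connectivity in their place. The difference between $\B\cC(x,y)$ and the corresponding summand of $\NN\cC_1$ is measured by the classifying spaces of the homs of \emph{free} weak $\omega$-categories on pasting schemes. These homs lie in a class that is closed under taking non-empty homs. If all members of the class have $k$-connected classifying spaces, the bar construction shows that they all have $(k+1)$-connected ones. So these spaces are contractible, and the difference vanishes.

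The second theorem of \cite{ccg} extends Thomason's homotopy colimit theorem \cite{tho} to bicategories. There are later versions for lax diagrams of bicategories \cite{ccg2} and for braided monoidal categories \cite{gp}, and work in progress on strict $\omega$-categories is mentioned in \cite{ag}. In Theorem \ref{hct} we prove:

\begin{quote}\em
Every diagram $\cC:I^{\op}\to\Wk$ has a Grothendieck construction $\int_I\cC$, which is a weak $\omega$-category, and there is a natural homotopy equivalence $\B\int_I\cC\simeq\hoco_i\B\cC_i$.
\end{quote}

Finally, the formula for $\NN\cC$ computes the loop spaces of $\B\cC$ when the cells of $\cC$ are invertible. Batanin \cite{bat} attached a weak $\omega$-groupoid $\Pi Y$ to every space $Y$, and conjectured that weak $\omega$-groupoids model homotopy types. Cisinski \cite{cis} showed that a homotopy type can be recovered from its weak $\omega$-groupoid, and deduced that a version of $\Pi$ is faithful and conservative on homotopy categories. In Theorem \ref{hh} we obtain the full statement for the operad $L$:

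\begin{quote}\em
The functors $\B$ and $\Pi$ are mutually inverse equivalences between the homotopy theory of weak $\omega$-groupoids and that of spaces.
\end{quote}

The homotopy hypothesis for Grothendieck's $\infty$-groupoids, in which inverses are part of the algebraic structure, is the subject of the recent preprint \cite{oai2}. That work concerns a different category of objects and proceeds through Henry's pushout conjecture. Nothing from it is used here.

The paper is arranged as follows. Section 2 fixes the terminology and states the results that we quote. Section 3 introduces the classifying space and the $\Cat$-valued nerves, and Section 4 the geometric nerves. Section 5 proves the main theorem, Section 6 the homotopy colimit theorem, and Section 7 the results on weak $\omega$-groupoids.

\section{Preliminaries}

Nothing in this section is new.

\subsection{Some facts concerning categories and $2$-categories}
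Spaces are compactly generated. The ordered set $[n]$ is regarded as a category with an arrow $i\to j$ when $i\le j$. We write $|A|$ for the realization of the nerve of a small category $A$, and transfer homotopical terminology from $|A|$ to $A$. A simplicial category is realized degreewise and then as a simplicial space. A simplicial set has, naturally, the homotopy type of its category of elements.

A space is \emph{$k$-connected}, for $k\ge-1$, if it is non-empty and its $\pi_i$ are trivial for $i\le k$. A map is \emph{$k$-connected}, for $k\ge0$, if all its homotopy fibres are $(k-1)$-connected. A category $A$ is \emph{aspherical} if $|A|$ is contractible. A functor $F:A\to A'$ is \emph{aspherical} if all the comma categories $F/a'$ are.

The nerve of a $2$-category $\cA$ is the simplicial category
\[
[p]\longmapsto\bigsqcup_{x_0,\dots,x_p}\cA(x_0,x_1)\times\cdots\times\cA(x_{p-1},x_p).
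\]
We write $|\cA|$ for its realization, and $h\cA$ for the category with the objects of $\cA$ and hom-sets $\pi_0\cA(x,y)$. In the following standard facts, simplicial spaces are degreewise realizations of bisimplicial sets.

\begin{itemize}
\item[(H1)] A map of simplicial spaces that is $(n-p)$-connected in each degree $p\le n$ has an $n$-connected realization \cite[Lemma 2.4]{erw}. In particular, degreewise weak equivalences realize to weak equivalences.

\item[(H2)] If all the categories $F/a'$ are $k$-connected, then $F$ is $(k+1)$-connected. This is Quillen's Theorem A \cite{qui} with the estimate given by (H1), since $|F|$ is equivalent to $\hoco_{a'}|F/a'|\to\hoco_{a'}*$. If $F$ is aspherical, then $\el(F^*X)\to\el X$ is a weak equivalence for every presheaf $X$ on $A'$, because its comma categories are again the $F/a'$; see \cite{mal}.

\item[(H3)] For a functor $G:J\to\Cat$, there is a natural homotopy equivalence from $\hoco_j|Gj|$ to the realization of the Grothendieck construction on $G$ \cite[Theorem 1.2]{tho}.

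\item[(H4)] Let $X$ be a simplicial space that is degreewise equivalent to the nerve of a $2$-category $\cA$ for which $h\cA$ is a groupoid. If an augmentation $X\to Y$ induces a homotopy equivalence $|X|\to Y$, then $(d_1,d_0):X_1\to X_0\times^h_YX_0$ is a weak equivalence. This is the effectivity of groupoid objects in spaces \cite[Corollary 6.1.3.20]{htt}; compare \cite[Propositions 1.5 and 1.6]{seg}.
\end{itemize}

Part (b) of the next lemma is a form of Theorem A for $2$-categories \cite{bc}.

\begin{lemma}\label{2cat}
Let $F:\cA\to\cA'$ be a $2$-functor.
\begin{enumerate}
\item[(a)] If $F$ is bijective on objects and $k$-connected on every hom-category, with $k\ge0$, then $|F|$ is $(k+1)$-connected.
\item[(b)] Suppose that for each object $z$ of $\cA'$ there is a $1$-cell $e:Fx\to z$ such that $e\circ F(-):\cA(y,x)\to\cA'(Fy,z)$ is a weak equivalence for all $y$. Then $|F|$ is a homotopy equivalence.
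\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map of nerves is bijective in degree $0$ and $k$-connected in the other degrees, so (H1) applies.

(b) Let $W(F,z)$ be the realization of the simplicial category of strings $y_0\to\cdots\to y_p$, $Fy_p\to z$. The hypothesis gives a degreewise equivalence $W(1_\cA,x)\to W(F,z)$, whose source is contractible by an extra degeneracy.

Now let $W(F)$ be the realization of the bisimplicial category of strings
\[
y_0\to\cdots\to y_p,\qquad Fy_p\to z_0\to\cdots\to z_q.
\]
Realizing first in $p$ shows that $W(F)\to|\cA'|$ is an equivalence. Realizing first in $q$, and using an extra degeneracy, shows that $W(F)\to|\cA|$ is an equivalence. The same holds for $1_{\cA'}$. The evident map $W(F)\to W(1_{\cA'})$ covers the identity of $|\cA'|$ on one side and $|F|$ on the other, so $|F|$ is an equivalence.
\end{proof}

\subsection{Globular sets and pasting schemes}
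In the category $\Glob$ of globular sets, $D_n$ is the $n$-globe and $\partial D_n$ is its boundary, with $\partial D_0=\emptyset$. For objects $x,y$ of a globular set $X$, the cells from $x$ to $y$ form a globular set $X(x,y)$. The \emph{iterated homs} of $X$ are $X$ itself, the $X(x,y)$, their homs, and so on. The iterated homs of a map are defined likewise. A map is a \emph{trivial fibration} if it has the right lifting property against all $\partial D_n\to D_n$, that is, if all its iterated homs are surjective on objects.

The suspension $\Sigma S$ has two objects $0,1$, with $\Sigma S(0,1)=S$ and all other homs empty. \emph{Pasting schemes} are defined inductively: if $T_1,\dots,T_n$ are pasting schemes, with $n\ge0$, then so is the end-to-end wedge
\[
T=\Sigma T_1\vee\cdots\vee\Sigma T_n,
\]
which is $D_0$ when $n=0$. Its objects are $0,\dots,n$, and we put $\ell T=n$. We identify $T$ with the list $(T_1,\dots,T_n)$, so that $\vee$ is strictly associative and unital. For $a\le b$, put $T[a,b]=\Sigma T_{a+1}\vee\cdots\vee\Sigma T_b\subseteq T$.

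Let $X^*$ be the free strict $\omega$-category on $X$. Then
\begin{equation}\label{free}
T^*(a,b)=T_{a+1}^*\times\cdots\times T_b^*\quad(a\le b),\qquad T^*(a,b)=\emptyset\quad(a>b).
\end{equation}
The $T^*$ span Joyal's full subcategory $\Theta$ of the category $\Str$ of strict $\omega$-categories.

\subsection{Some conventions on weak $\omega$-categories}
We follow \cite[Chapters 8 and 9]{lei}. A \emph{globular operad} is a monad $P$ on $\Glob$ with a cartesian monad morphism to $(-)^*$. Thus an $n$-cell of $PX$ is an $n$-dimensional \emph{operation}, whose \emph{arity} is a pasting scheme $U$ of dimension at most $n$, together with a globular map $U\to X$. The operad is \emph{contractible} if $PX\to X^*$ is a trivial fibration for all $X$, or equivalently for $X=1$. A \emph{contraction} is a choice of the positive-dimensional lifts for $X=1$.

There is an initial operad with contraction $L$. Its algebras are the \emph{weak $\omega$-categories}. They form a category $\Wk$, whose morphisms are called \emph{strict functors}. Every contractible operad $P$ receives a morphism from $L$, along which we regard $P$-algebras as weak $\omega$-categories. This makes $\Str$ a full subcategory of $\Wk$. Let $\Theta_L\subset\Wk$ be the full subcategory of the free algebras $LT$ on pasting schemes. We use four facts.

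\begin{itemize}
\item[(L1)] The only $0$-dimensional operation of $L$ is the identity, so $\Ob LX=\Ob X$. Indeed, the operations whose $0$-source and $0$-target are the identity form a suboperad closed under the contraction.

\item[(L2)] The homs $\cC(x,y)$ of a weak $\omega$-category are weak $\omega$-categories, functorially with respect to strict functors \cite[\S3]{cf}.

\item[(L3)] The functor $\cC\mapsto\Hom(L-,\cC)$ from $\Wk$ to presheaves on $\Theta_L$ is fully faithful. Its essential image consists of the presheaves whose restriction to globular maps has the form $\Glob(-,X)$ \cite[Theorem 1.17]{ber}.

\item[(L4)] There is a comonad $Q$ on $\Wk$ whose counit $\varepsilon:Q\cC\to\cC$ is a trivial fibration, given as follows \cite{gar}. Put $Q_{-1}\cC=\emptyset$. Let $G_n\cC$ be the set of pairs consisting of a map $b:\partial D_n\to Q_{n-1}\cC$ and an $n$-cell of $\cC$ with boundary $\varepsilon b$. Obtain $Q_n\cC$ from $Q_{n-1}\cC$ by attaching a copy of $LD_n$ along $L\partial D_n$ for each such pair. Then $Q\cC=\operatorname{colim}_nQ_n\cC$.
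\end{itemize}
Following Garner, a \emph{weak functor} $\cC\rightsquigarrow\cD$ is a strict functor $Q\cC\to\cD$.

The contraction provides identities $1_x$ and binary composites $w\circ v$ of $1$-cells. We call a $1$-cell $v:x\to y$ \emph{homotopy invertible} if there is $w:y\to x$ such that $w\circ v$ and $v\circ w$ are joined to $1_x$ and $1_y$ by zigzags of $2$-cells.

\begin{definition}\label{defeq}
A strict functor is an \emph{equivalence} if each of its iterated homs $G:X\to Y$ has the following property: for every object $z$ of $Y$, there are an object $x$ of $X$ and a homotopy invertible $1$-cell $Gx\to z$.
\end{definition}

Trivial fibrations are equivalences. So are the $\omega$-weak equivalences of Fujii, Hoshino and Maehara \cite{fhm}, for which the $1$-cell must be invertible in the stronger, coinductive sense.

\section{The classifying space and the $\Cat$-valued nerves of a weak $\omega$-category}

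A \emph{pasting diagram} in $\cC$ is a pair $(T,f)$, where $f:LT\to\cC$ is a strict functor, or equivalently a globular map $T\to\cC$. These are the objects of $\Theta_L/\cC$. We identify an object $x$ of $\cC$ with $(D_0,x)$, and a $1$-cell $v$ with $(D_1,v)$.

\begin{definition}
The \emph{classifying space} of a weak $\omega$-category $\cC$ is $\B\cC=|\Theta_L/\cC|$.
\end{definition}

This is what Cisinski \cite{cis} calls the categorical realization of Berger's cellular nerve. The space $\B(LT)$ is contractible, since $\Theta_L/LT$ has a terminal object. We abbreviate $\B(\cC(x,y))$ to $\B\cC(x,y)$, and $L(T[a,b])$ to $LT[a,b]$.

\begin{lemma}\label{restr}
The globular subset $LT[a,b]\subseteq LT$ consists of the objects $a,\dots,b$ and all the cells between them. Every strict functor $\theta:LS\to LT$ is non-decreasing on objects, and restricts to strict functors $LS[i,j]\to LT[\theta i,\theta j]$.
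\end{lemma}

\begin{proof}
The objects of $LT$ are those of $T$, by (L1). A cell of positive dimension is an operation, of arity $U$ say, together with a globular map $g:U\to T$. It lies in $LT(g(0),g(\ell U))$. Since $g$ takes consecutive objects to consecutive objects, we have $g(0)\le g(\ell U)$, and $g$ factors through $T[g(0),g(\ell U)]$. This proves the first assertion, and shows that $LT(a,b)=\emptyset$ for $a>b$. The second assertion follows, because each $S(i-1,i)$ is non-empty.
\end{proof}

We define a strict $2$-category $\PP\cC$ with the same objects as $\cC$. The objects of $\PP\cC(x,y)$ are the pasting diagrams $(T,f)$ with $f(0)=x$ and $f(\ell T)=y$. Its arrows are the arrows of $\Theta_L/\cC$ that preserve the first and last objects. Horizontal composition is the wedge of diagrams, and the identity of $x$ is $(D_0,x)$. The wedge is functorial because $L(S\vee S')$ is the pushout of $LS$ and $LS'$ over $LD_0$.

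\begin{definition}
The \emph{Grothendieck nerve} $\NN\cC$ is the nerve of the $2$-category $\PP\cC$. The \emph{marked nerve} $\MM\cC$ is the simplicial category whose objects in degree $p$ are the triples $(T,f,t)$, where $(T,f)$ is a pasting diagram and $t:[p]\to[\ell T]$ is non-decreasing. Its arrows are the arrows of $\Theta_L/\cC$ that preserve $t$, and the simplicial operators act on $t$.
\end{definition}

Forgetting $t$ gives the augmentation $\pi:\MM\cC\to\Theta_L/\cC$ in \eqref{A}. By Lemma \ref{restr}, restricting $f$ to $T[t_0,t_1],\dots,T[t_{p-1},t_p]$ gives a simplicial functor $\rho:\MM\cC\to\NN\cC$. In degree $0$ it is $(T,f,t)\mapsto f(t_0)$.

\begin{lemma}\label{sigma}
Suspension defines a functor
\[
\Sigma:\Theta_L/\cC(x,y)\longrightarrow\PP\cC(x,y),
\]
natural in $(\cC,x,y)$, whose comma category over $(T,f)$ is isomorphic to $\Theta_L/\big(LT(0,\ell T)\big)$.
\end{lemma}

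\begin{proof}
A strict functor $LS\to\cC(x,y)$ is a globular map $S\to\cC(x,y)$. It therefore amounts to a strict functor $L\Sigma S\to\cC$ taking $0,1$ to $x,y$. This bijection is natural in $(\cC,x,y)$. By (L2) and the Yoneda lemma, $LS\mapsto(L\Sigma S,0,1)$ is a functor on $\Theta_L$ in a unique way that makes the bijection natural in $LS$ as well. This defines $\Sigma$.

An object of $\Sigma/(T,f)$ is determined by a strict functor $L\Sigma S\to LT$ preserving the first and last objects, that is, by a strict functor $LS\to LT(0,\ell T)$. Naturality in $LS$ identifies the arrows.
\end{proof}

\begin{remark}
The $2$-category $\PP\cC$ is a globular analogue of the necklace construction of Dugger and Spivak \cite{ds}. Since its composition only juxtaposes diagrams, it is strictly associative whatever the coherence cells of $\cC$ may be. What has to be proved is that its hom-categories have the homotopy types of the homs of $\cC$.
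\end{remark}

\section{The geometric nerves of a weak $\omega$-category}

Let $\mathcal O:\Delta\to\Str$ be Street's cosimplicial object of orientals \cite{str}. The Street nerve of a strict $\omega$-category $Z$ is $\Delta^{\mathrm s}Z=\Hom(\mathcal O_\bullet,Z)$. We quote the following from Ara and Maltsiniotis.

\begin{theorem}[\cite{am}]\label{AM}
For every strict $\omega$-category $Z$, the simplicial set $\Delta^{\mathrm s}Z$ and the category $\Theta/Z$ have the same homotopy type. For $Z=\mathcal O_p$ they are contractible.
\end{theorem}

The first assertion is the main theorem of \cite{am}. The second holds because $\mathcal O_p\to\mathcal O_0$ is a deformation retraction for lax transformations; see the appendix of that paper. We call $Z$ \emph{aspherical} if $\Theta/Z$ is.

\begin{definition}
The \emph{geometric nerve} of a weak $\omega$-category $\cC$ is the simplicial set
\[
\Delta\cC:[p]\longmapsto\Hom(Q\mathcal O_p,\cC)
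\]
of weak functors $\mathcal O_p\rightsquigarrow\cC$.

A \emph{system of shapes} is a functor $u:A\to\Str$ on a small category such that every $u(a)$ is aspherical, and such that the category $u/Z$ is aspherical for every aspherical strict $\omega$-category $Z$. The \emph{geometric nerve of shape $u$} is the presheaf $\Delta_u\cC:a\mapsto\Hom(Qu(a),\cC)$ on $A$.
\end{definition}

The condition on $u/Z$ holds whenever the strict nerve $\Hom(u-,Z)$ has the homotopy type of $\Delta^{\mathrm s}Z$ for all $Z$. Thus $\mathcal O$ and the inclusion of $\Theta$ are systems of shapes. Reversing the cells in any given set of dimensions is an involution of $\Str$ that preserves $\Theta$, so it takes systems of shapes to systems of shapes. This gives all the variants of the orientals that correspond to the choice between lax and oplax functors in \cite{ccg}. Every $\Delta_u\cC$ is functorial with respect to weak functors.

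\begin{lemma}\label{lift}
If a strict functor $q:X\to Y$ is a trivial fibration, then $\Delta X\to\Delta Y$ is a trivial Kan fibration.
\end{lemma}

\begin{proof}
Put $\Delta^{(n)}X=\Hom(Q_n\mathcal O_\bullet,X)$. Then $\Delta X$ is the limit of the tower of simplicial sets $\Delta^{(n)}X\times_{\Delta^{(n)}Y}\Delta Y$, which starts with $\Delta Y$ at $n=-1$. By (L4), the $n$th map of the tower is a pullback of
\begin{equation}\label{cot}
\mathbf{Set}(G_n\mathcal O_\bullet,X_n)\longrightarrow\mathbf{Set}(G_n\mathcal O_\bullet,V_n),
\qquad V_n=\Glob(\partial D_n,X)\times_{\Glob(\partial D_n,Y)}Y_n.
\end{equation}
The map $X_n\to V_n$ is surjective by hypothesis.

The two cofaces $G_n\mathcal O_0\to G_n\mathcal O_1$ agree on no element, because the two cofaces $\mathcal O_0\to\mathcal O_1$ agree on no cell. A cosimplicial set with this property is cofibrant, that is, its latching maps are injective \cite[X, 4.2]{bk}. A lifting problem for \eqref{cot} against $\partial\Delta[p]\to\Delta[p]$ is a lifting problem for $X_n\to V_n$ against the $p$th latching map, so it has a solution. Hence every map in the tower is a trivial Kan fibration, and so is $\Delta X\to\Delta Y$.
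\end{proof}

We now complete diagram \eqref{A}. Fix a system of shapes $u:A\to\Str$, and let $\cE\subset\Str$ be the full subcategory of all the $\mathcal O_p$ and all the $u(a)$. Let $\cK$ be the small category whose objects are the trivial fibrations
\[
LT\to T^*\quad(T\text{ a pasting scheme}),\qquad \varepsilon:QZ\to Z\quad(Z\in\cE),
\]
and whose arrows are the commutative squares of strict functors. There are evident functors $\Theta_L\to\cK$ and $\cE\to\cK$, and hence also $\Delta\to\cK$ and $A\to\cK$.

Let $\cK/\cC$ be the category of elements of the presheaf $(X\to Z)\mapsto\Hom(X,\cC)$ on $\cK$. This presheaf restricts on $\Theta_L$, $\Delta$ and $A$ to the cellular nerve, to $\Delta\cC$ and to $\Delta_u\cC$. These restrictions give the three remaining arrows of \eqref{A}.

\section{The homotopy invariance theorem}

This section is devoted to the following result.

\begin{theorem}\label{main}
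Let $\cC$ be a weak $\omega$-category and let $u$ be a system of shapes.
\begin{enumerate}
\item[(i)] Every arrow in \eqref{A} realizes to a homotopy equivalence. Thus, naturally with respect to strict functors,
\[
\B\cC\simeq|\Delta\cC|\simeq|\el\Delta_u\cC|\simeq|\MM\cC|\simeq|\NN\cC|.
\]
\item[(ii)] For every $p$, suspension induces a homotopy equivalence
\[
\bigsqcup_{x_0,\dots,x_p}\B\cC(x_0,x_1)\times\cdots\times\B\cC(x_{p-1},x_p)\longrightarrow|\NN\cC_p|.
\]
\item[(iii)] If $F:\cC\to\cD$ is an equivalence, then $\B F$ is a homotopy equivalence.
\end{enumerate}
\end{theorem}

Part (i) is the conjunction of Theorems \ref{marked} and \ref{geom} below, part (ii) follows from Theorem \ref{homs}, and part (iii) is Theorem \ref{inv}. The central step is Theorem \ref{contr}.

\begin{theorem}\label{marked}
The maps $\B\cC\leftarrow|\MM\cC|\to|\NN\cC|=|\PP\cC|$ induced by $\pi$ and $\rho$ are homotopy equivalences. Moreover, $\rho$ is a degreewise weak equivalence.
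\end{theorem}

\begin{proof}
A $q$-simplex of the nerve of $\MM\cC_p$ is a chain $(T^0,f^0)\to\cdots\to(T^q,f^q)$ in $\Theta_L/\cC$ together with a map $[p]\to[\ell T^0]$. For fixed $q$ and varying $p$, we therefore obtain a disjoint union of standard simplices $\Delta[\ell T^0]$, one for each chain. The map $\pi$ collapses each of them to a point, so $|\pi|$ is an equivalence by (H1).

Let $\iota_p:\NN\cC_p\to\MM\cC_p$ send a string of $p$ diagrams, of shapes $S^1,\dots,S^p$, to their wedge, marked at the two ends and at the junctions. For $p=0$, let it send $x$ to $(D_0,x,0)$. For $p>0$, an arrow from such a wedge to $(T,f,t)$ is a family of strict functors $LS^i\to LT$ over $\cC$ taking the first and last objects to $t_{i-1}$ and $t_i$. By Lemma \ref{restr}, these factor uniquely through the $LT[t_{i-1},t_i]$. Hence $\iota_p$ is left adjoint to $\rho_p$. The same is true for $p=0$, since a strict functor out of $LD_0$ is just an object. So every $\rho_p$ is a weak equivalence, and (H1) finishes the proof.
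\end{proof}

\begin{definition}
For objects $x,y$ of a globular set $Y$, write $x\le y$ when $Y(x,y)\ne\emptyset$. A globular set $X$ is \emph{order-contractible} if it is non-empty and if, for each non-empty iterated hom $Y$ of $X$, the relation $\le$ is a preorder on $\Ob Y$ with contractible nerve.
\end{definition}

\begin{lemma}\label{oc}
Order-contractible globular sets are closed under finite products and under taking non-empty homs. If $X\to Y$ is a trivial fibration and $Y$ is order-contractible, then so is $X$. For every contractible operad $P$ and every pasting scheme $T$, the globular set $PT$ is order-contractible, and $PT(x,y)$ is non-empty if the image of $x$ in $[\ell T]$ is at most that of $y$.
\end{lemma}

\begin{proof}
Closure under non-empty homs is immediate. The terminal globular set is order-contractible. The iterated homs of a binary product are products of iterated homs, and they carry the product preorders.

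An iterated hom $q$ of a trivial fibration is again a trivial fibration. So it is surjective on objects, and $x\le y$ holds if and only if $qx\le qy$. If its target is preordered by $\le$, it is therefore an equivalence of preorders. This proves the second assertion.

By \eqref{free} and induction on the dimension of $T$, each $T^*$ is order-contractible. The last assertion follows from the trivial fibration $PT\to T^*$.
\end{proof}

\begin{theorem}\label{contr}
If the underlying globular set of a weak $\omega$-category $X$ is order-contractible, then $\B X$ is contractible.
\end{theorem}

\begin{proof}
We show, by induction on $k\ge-1$, that $\B X$ is $k$-connected for \emph{all} such $X$. This holds for $k=-1$ because $X$ has an object. Assume that it holds for $k$.

For each pasting scheme $T$, the weak $\omega$-category $LT(0,\ell T)$ is order-contractible by Lemma \ref{oc}. Its classifying space is therefore $k$-connected. By Lemma \ref{sigma} and (H2), the map
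\[
|\Sigma|:\B X(x,y)\longrightarrow|\PP X(x,y)|
\]
is $(k+1)$-connected for all objects $x,y$ of $X$. In particular, it is surjective on components.

If $x\not\le y$, it follows that $\PP X(x,y)$ is empty. If $x\le y$, then $X(x,y)$ is order-contractible. So $\B X(x,y)$ is $k$-connected by the induction hypothesis, and hence so is $\PP X(x,y)$.

Regard the preorder $(\Ob X,\le)$ as a $2$-category whose hom-categories are empty or terminal. We have shown that the identity on objects extends to a $2$-functor $\PP X\to(\Ob X,\le)$ which is $(k+1)$-connected on every hom-category. By Lemma \ref{2cat}(a), its realization is $(k+2)$-connected. The target is contractible, so $|\PP X|$ is $(k+1)$-connected. By Theorem \ref{marked}, so is $\B X$.
\end{proof}

\begin{theorem}\label{homs}
The following natural maps are homotopy equivalences:
\begin{enumerate}
\item[(a)] $|\Sigma|:\B\cC(x,y)\to|\PP\cC(x,y)|$, for all objects $x,y$ of a weak $\omega$-category $\cC$;
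\item[(b)] $\B(\cC\times\cD)\to\B\cC\times\B\cD$, for all weak $\omega$-categories $\cC$ and $\cD$;
\item[(c)] $\B\cC\to|\Theta_P/\cC|$, for every algebra $\cC$ over a contractible operad $P$, where $\Theta_P$ is the category of free $P$-algebras on pasting schemes.
\end{enumerate}
\end{theorem}

\begin{proof}
Each map realizes a functor whose comma categories have the form $\Theta_L/X$. In (a), $X=LT(0,\ell T)$, by Lemma \ref{sigma}. In (b), over a pair of diagrams of shapes $S$ and $T$, we have $X=LS\times LT$. In (c), over a diagram $PT\to\cC$, we have $X=PT$. All of these are order-contractible by Lemma \ref{oc}, so Theorem \ref{contr} and (H2) apply.
\end{proof}

We can now describe $h\PP\cC$. By (a), $\PP X(x,y)$ is non-empty exactly when $X(x,y)$ is. Hence $\pi_0\B X=\pi_0|\PP X|$ is the set of objects of $X$ modulo zigzags of $1$-cells. Applying this to $X=\cC(x,y)$, and using (a) again, we find that the arrows of $h\PP\cC$ are the $1$-cells of $\cC$ modulo zigzags of $2$-cells. The operations of composition and identity give arrows
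\begin{equation}\label{comp}
(D_1,w\circ v)\to(D_1,v)\vee(D_1,w),\qquad (D_1,1_x)\to(D_0,x)
\end{equation}
in the hom-categories of $\PP\cC$. So composites and identities in $h\PP\cC$ are induced by those of $\cC$, and a $1$-cell is homotopy invertible if and only if it is invertible in $h\PP\cC$.

\begin{theorem}\label{inv}
If $F:\cC\to\cD$ is an equivalence, then $\B F$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
We show, by induction on $k\ge0$, that $\B F$ is $k$-connected for all equivalences $F$. The case $k=0$ follows from the description of $\pi_0$ above. Assume the claim for $k$, and factor $\PP F$ as
\[
\PP\cC\longrightarrow\cA\longrightarrow\PP\cD,\qquad \Ob\cA=\Ob\cC,\quad\cA(x,y)=\PP\cD(Fx,Fy).
\]
The homs of $F$ are equivalences. By the induction hypothesis and Theorem \ref{homs}(a), the first $2$-functor is $k$-connected on hom-categories. Its realization is therefore $(k+1)$-connected, by Lemma \ref{2cat}(a).

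Every object $z$ of $\cD$ receives a $1$-cell $e:Fx\to z$ that is invertible in $h\PP\cD$. Composition with $e$ is then a weak equivalence $\PP\cD(Fy,Fx)\to\PP\cD(Fy,z)$ for all $y$. By Lemma \ref{2cat}(b), the second $2$-functor realizes to a homotopy equivalence. Hence $|\PP F|$ is $(k+1)$-connected, and so is $\B F$ by Theorem \ref{marked}.
\end{proof}

The last step uses Grothendieck's method of aspherical functors, which is also the method of \cite[\S4]{am}.

\begin{theorem}\label{geom}
The functors from $\Theta_L/\cC$, $\el\Delta\cC$ and $\el\Delta_u\cC$ to $\cK/\cC$ are weak equivalences.
\end{theorem}

\begin{proof}
Let $q:X\to Z$ be an object of $\cK$. It is a trivial fibration, and $Z$ is strict and aspherical.

Every strict functor $LT\to Z$ factors uniquely through $T^*$. So the comma category of $\Theta_L\to\cK$ over $q$ is $\Theta_L/X$. By Theorems \ref{inv} and \ref{homs}(c), we have $\B X\simeq\B Z\simeq|\Theta/Z|$, which is contractible. Thus $\Theta_L\to\cK$ is aspherical.

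The comma category of $\Delta\to\cK$ over $q$ is the category of elements of the simplicial set $\Delta X\times_{\Delta Z}\Delta^{\mathrm s}Z$, where $\Delta^{\mathrm s}Z\to\Delta Z$ is composition with $\varepsilon$. By Lemma \ref{lift}, this simplicial set is weakly equivalent to $\Delta^{\mathrm s}Z$, which is contractible by Theorem \ref{AM}. Thus $\Delta\to\cK$ is aspherical. By (H2), the first two functors in the statement are weak equivalences.

Finally, let $\cE/\cC$ be the category of elements of the presheaf $Z\mapsto\Hom(QZ,\cC)$ on $\cE$. Both $\Delta\to\cE$ and $A\to\cE$ are aspherical, since $\mathcal O$ and $u$ are systems of shapes. So $\el\Delta\cC\to\cE/\cC$ and $\el\Delta_u\cC\to\cE/\cC$ are weak equivalences. By two-out-of-three, so is $\cE/\cC\to\cK/\cC$, and hence so is $\el\Delta_u\cC\to\cK/\cC$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}\label{rstrict}
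If $\cC$ is strict, then $\Delta^{\mathrm s}\cC\to\Delta\cC$ is a weak equivalence, so that $\B\cC$ has the homotopy type studied in \cite{am}. Indeed, consider the map of presheaves on $\cK$ given at $X\to Z$ by $\Hom(Z,\cC)\to\Hom(X,\cC)$. It restricts to an isomorphism on $\Theta_L$, and to the map in question on $\Delta$. Both $\Theta_L\to\cK$ and $\Delta\to\cK$ are aspherical, so (H2) gives the claim.
\end{remark}

\begin{remark}\label{rbicat}
By coherence, a bicategory $\cC$, with only identity cells above dimension two, is an algebra over a contractible operad. The nerves in \eqref{A} are not isomorphic to the ten nerves of \cite{ccg}, but they have the same homotopy type.

To see this, take the usual strictification $\cC\leftarrow\cC'\to\cC''$. The $1$-cells of $\cC'$ are formal bracketed composites, those of the $2$-category $\cC''$ are strings, and both arrows are strict biequivalences. They are equivalences in the sense of Definition \ref{defeq}, so $\B\cC\simeq\B\cC''\simeq|\Delta^{\mathrm s}\cC''|$. The classifying space of \cite{ccg} is also equivalent to $|\Delta^{\mathrm s}\cC''|$, by Theorem 6.1 and Proposition 7.1 of that paper.
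\end{remark}

\section{The homotopy colimit theorem for weak $\omega$-categories}

Let $I$ be a small category and let $\cC:I^{\op}\to\Wk$ be a functor. We write $a^*:\cC_i\to\cC_j$ for the image of $a:j\to i$. As in \cite[Definition 7.2]{ccg}, let $\int_I\cC$ be the globular set whose objects are the pairs $(x,i)$ with $x\in\Ob\cC_i$, and whose homs are
\[
\Big(\int_I\cC\Big)\big((y,j),(x,i)\big)=\bigsqcup_{a:j\to i}\cC_j(y,a^*x).
\]

Let $T=\Sigma T_1\vee\cdots\vee\Sigma T_n$. Pasting schemes are connected, so a globular map $T\to\int_I\cC$ consists of a functor $\sigma:[n]\to I$, objects $x_k$ of $\cC_{\sigma k}$, and globular maps $T_k\to\cC_{\sigma(k-1)}(x_{k-1},\sigma_{k-1,k}^*x_k)$. By descending induction on $k$, these data amount to $\sigma$ together with strict functors
\begin{equation}\label{crossed}
f_k:LT[k,n]\to\cC_{\sigma k}\quad\text{such that}\quad f_k|_{LT[l,n]}=\sigma_{k,l}^*f_l\quad\text{for }k\le l.
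\end{equation}
For $\theta:LS\to LT$, Lemma \ref{restr} allows us to put
\[
\theta^*\big(\sigma,(f_k)_k\big)=\big(\sigma\theta,\ (f_{\theta k}\circ\theta|_{LS[k,\ell S]})_k\big).
\]
This extends $\Glob(-,\int_I\cC)$ to a presheaf on $\Theta_L$.

\begin{definition}
The \emph{Grothendieck construction} on $\cC$ is the weak $\omega$-category $\int_I\cC$ that this presheaf determines by (L3).
\end{definition}

For example, $1$-cells compose by the rule $(w,a)\circ(v,b)=(b^*w\circ v,ab)$.

\begin{lemma}\label{initial}
If $I$ has an initial object $o$, then the inclusion $s:\cC_o\to\int_I\cC$ induces a homotopy equivalence on classifying spaces.
\end{lemma}

\begin{proof}
Write $a_i:o\to i$ for the unique arrow. In terms of \eqref{crossed}, $s$ sends $f:LT\to\cC_o$ to the constant functor at $o$ together with the restrictions of $f$. The formula $r(\sigma,(f_k))=a_{\sigma0}^*f_0$ is natural on $\Theta_L$, so it defines a strict functor $r:\int_I\cC\to\cC_o$ with $rs=1$.

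Let $z=(x,i)$, so that $rz=a_i^*x$. For every object $y$ of $\cC_o$, the functor $r$ maps $(\int_I\cC)(sy,z)$ isomorphically onto $\cC_o(y,rz)$. Put $e=(1_{rz},a_i):srz\to z$, and consider
\[
\PP\cC_o(y,rz)\xrightarrow{\ e\circ\PP s(-)\ }\PP\big(\textstyle\int_I\cC\big)(sy,z)\xrightarrow{\ \PP r\ }\PP\cC_o(y,rz).
\]
The second functor is a weak equivalence by Theorem \ref{homs}(a). The composite is composition with $(D_1,1_{rz})$, which is homotopic to the identity by \eqref{comp}. So the first functor is a weak equivalence. Now apply Lemma \ref{2cat}(b) to $\PP s$, and use Theorem \ref{marked}.
\end{proof}

\begin{theorem}\label{hct}
For every functor $\cC:I^{\op}\to\Wk$, there is a natural zigzag of homotopy equivalences
\[
\hoco_{i\in I^{\op}}\B\cC_i\ \simeq\ \B\!\int_I\cC.
\]
\end{theorem}

\begin{proof}
Let $\Gamma$ be the ordinary Grothendieck construction on $i\mapsto\Theta_L/\cC_i$. Its objects are the triples $(i,T,f)$ with $f:LT\to\cC_i$. An arrow $(i,S,g)\to(j,T,f)$ is a pair $(a:j\to i,\ \theta:LS\to LT)$ with $f\theta=a^*g$. By (H3), it suffices to prove that the functor
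\[
\Phi:\Theta_L/\textstyle\int_I\cC\to\Gamma,\qquad \Phi\big(T,\sigma,(f_k)\big)=(\sigma0,T,f_0),\qquad\Phi(\theta)=(\sigma_{0,\theta0},\theta),
\]
is aspherical.

Fix $(j,T,f)$, and define a diagram $\cD:(j\backslash I)^{\op}\to\Wk$ by the pullbacks
\[
\cD(a:j\to i)=\cC_i\times_{\cC_j}LT
\]
of $a^*$ and $f$. By \eqref{crossed}, a strict functor $LS\to\int_{j\backslash I}\cD$ consists of
\begin{itemize}
\item a strict functor $(\sigma,(g_k)):LS\to\int_I\cC$,
\item an arrow $a:j\to\sigma0$, and
\item strict functors $\theta_k:LS[k,\ell S]\to LT$, all of them restrictions of $\theta_0$, such that $f\theta_k=a^*\sigma_{0,k}^*g_k$.
\end{itemize}
The equations for $k>0$ follow by restriction from the equation $f\theta_0=a^*g_0$. So these data are exactly an object of $\Phi/(j,T,f)$. The correspondence is compatible with composition by arrows of $\Theta_L$, and gives an isomorphism
\[
\Phi/(j,T,f)\cong\Theta_L/\textstyle\int_{j\backslash I}\cD.
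\]
The category $j\backslash I$ has the initial object $1_j$, and $\cD(1_j)=LT$. By Lemma \ref{initial}, the right-hand side has the homotopy type of $\B(LT)$, which is contractible.
\end{proof}

\begin{remark}
By Theorem \ref{main}, the result also reads $\hoco_i\Delta\cC_i\simeq\Delta\int_I\cC$, which is the form of \cite[Theorem 7.3]{ccg}. A diagram whose transition maps are weak functors gives a diagram of strict functors $i\mapsto Q\cC_i$, since $Q$ is a comonad. Theorem \ref{hct} applies to the latter, and $\B Q\cC_i\simeq\B\cC_i$ by Theorem \ref{inv}.
\end{remark}

\section{The classifying spaces of weak $\omega$-groupoids}

A weak $\omega$-category is a \emph{weak $\omega$-groupoid} if, in each of its iterated homs, every $1$-cell $v:x\to y$ admits a $1$-cell $w:y\to x$ and $2$-cells $w\circ v\to1_x$ and $v\circ w\to1_y$. In other words, all its cells of positive dimension are coinductively invertible. The homs of a weak $\omega$-groupoid are weak $\omega$-groupoids.

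For any $\cC$, each object $(T,f)$ of $\PP\cC(x,y)$ comes with natural arrows $x\to(T,f)\leftarrow y$ in $\Theta_L/\cC$, given by the first and last objects of $T$. They define a map $\lambda'$ from $|\PP\cC(x,y)|$ to the space of paths from $x$ to $y$ in $\B\cC$. We obtain a natural map
\[
\lambda=\lambda'\circ|\Sigma|:\B\cC(x,y)\longrightarrow\Path(\B\cC;x,y).
\]

\begin{theorem}\label{loop}
If every $1$-cell of $\cC$ is homotopy invertible, then $\lambda$ is a weak homotopy equivalence for all $x,y$.
\end{theorem}

\begin{proof}
The category $h\PP\cC$ is a groupoid. By Theorem \ref{marked} and (H4), the map
\[
|\MM\cC_1|\to|\MM\cC_0|\times^h_{\B\cC}|\MM\cC_0|
\]
is a weak equivalence. The category $\MM\cC_0$ is a disjoint union of categories $M_x$, one for each object $x$, and $(D_0,x,0)$ is initial in $M_x$. Restricting to the summand of $(x,y)$ and composing with $\iota_1$, we get a weak equivalence
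\[
|\PP\cC(x,y)|\to|M_x|\times^h_{\B\cC}|M_y|.
\]
The contractions of $|M_x|$ and $|M_y|$ to their initial objects deform this map into $\lambda'$ followed by the inclusion of $\Path(\B\cC;x,y)$. That inclusion is a weak equivalence. Hence so is $\lambda'$, and so is $\lambda$ by Theorem \ref{homs}(a).
\end{proof}

For a weak $\omega$-groupoid $\cC$, let $\pi_0\cC$ be the set of objects modulo $1$-cells, and put $\pi_n(\cC,x)=\pi_{n-1}(\cC(x,x),1_x)$.

\begin{corollary}
For weak $\omega$-groupoids there are natural bijections $\pi_n(\cC,x)\cong\pi_n(\B\cC,x)$. For a strict functor $F$ between weak $\omega$-groupoids, the following are equivalent: $F$ is an equivalence; $\B F$ is a homotopy equivalence; $F$ is bijective on $\pi_0$ and on all $\pi_n$ at all objects.
\end{corollary}

\begin{proof}
The second arrow in \eqref{comp} gives a natural path from $\lambda(1_x)$ to the constant loop. So the bijections follow from Theorem \ref{loop} by induction on $n$, and the last two conditions are equivalent. If $\B F$ is a homotopy equivalence, Theorem \ref{loop} shows that the same holds for all the iterated homs of $F$. These are then surjective on $\pi_0$, so $F$ is an equivalence. The converse is Theorem \ref{inv}.
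\end{proof}

We recall Batanin's functor. Let $\|D_n\|$ be the $n$-ball, presented as the $n$-fold unreduced suspension of a point. With the inclusions of hemispheres, the balls form a coglobular space, which defines a functor $\|-\|:\Glob\to\Top$ with a right adjoint $\Pi$. The space $\|X\|$ is a CW-complex with one cell for each cell of $X$, and $\|T\|$ is contractible for every pasting scheme $T$.

A contractible operad acts naturally on $\Pi Y$; see \cite[\S9]{bat} or \cite[\S2]{cis}. We fix a morphism from $L$ to this operad, so that $\Pi$ takes values in $\Wk$. Since $\Hom(LT,\Pi Y)=\Top(\|T\|,Y)$, the Yoneda lemma makes $T\mapsto\|T\|$ a functor on $\Theta_L$.

If $Y$ is contractible, then $\Pi Y\to1$ is a trivial fibration. In that case $\Pi Y$ is a weak $\omega$-groupoid, and $\B\Pi Y$ is contractible by Theorem \ref{contr}. For general $Y$, each cell of $\Pi Y$ is in the image of some $\Pi\|D_n\|\to\Pi Y$. So $\Pi Y$ is always a weak $\omega$-groupoid.

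We shall compare natural maps by the method of acyclic models.

\begin{lemma}\label{models}
Let $E_\bullet$ be a coglobular object of a category $\mathcal V$, and put $U=\mathcal V(E_\bullet,-):\mathcal V\to\Glob$. Let $K:\mathcal V\to\Top$ be a functor such that every $K(E_n)$ is weakly contractible. Then there is a natural map $\|U(-)\|\to K$, and any two such maps are naturally homotopic.
\end{lemma}

\begin{proof}
By the Yoneda lemma, natural maps and natural homotopies are coglobular maps from $\|D_\bullet\|$ and from $\|D_\bullet\|\times[0,1]$ to $K(E_\bullet)$. They are constructed by induction on $n$. Each step extends a map from a sphere to $K(E_n)$ over a ball.
\end{proof}

Taking $E_n=LD_n$, we fix a natural map
\[
\kappa_\cC:\|\cC\|\longrightarrow\B\cC.
\]
We make the first choice in the induction so that $\kappa_\cC$ sends each object $x$ to the vertex $x$.

Call a map $\varphi:\|X\|\to Y$ \emph{$n$-full} if, for every $b:\partial D_n\to X$, each extension of $\varphi\|b\|$ to the ball is homotopic, relative to the boundary, to $\varphi\|c\|$ for some $n$-cell $c$ with boundary $b$. Call it \emph{full} if it is $n$-full for all $n\ge0$. The condition says that the fillers of $b$ meet every path component of the fibre over $\varphi\|b\|$ of the fibration $Y^{\|D_n\|}\to Y^{\|\partial D_n\|}$. Consequently:
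\begin{itemize}
\item[(F1)] $n$-fullness depends only on the homotopy class of $\varphi$;
\item[(F2)] if $g:Y\to Y'$ is a weak homotopy equivalence, then $\varphi$ is $n$-full if and only if $g\varphi$ is;
\item[(F3)] if $\varphi$ is full and $q:X'\to X$ is a trivial fibration, then $\varphi\|q\|$ is full.
\end{itemize}
Two parallel cells of $\Pi Y$ are joined by a cell exactly when they are homotopic relative to the boundary. Hence:
\begin{itemize}
\item[(F4)] a strict functor $X\to\Pi Y$ is an equivalence if and only if its adjoint $\|X\|\to Y$ is full.
\end{itemize}

\begin{proposition}\label{full}
If $\cC$ is a weak $\omega$-groupoid, then $\kappa_\cC$ is full.
\end{proposition}

\begin{proof}
We prove $n$-fullness for all such $\cC$ by induction on $n$. It holds for $n=0$, because every component of $\B\cC$ contains an object.

Since $\|D_{m+1}\|$ is the suspension of $\|D_m\|$, the map $\kappa_\cC$ induces maps
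\[
\kappa':\|\cC(x,y)\|\to\Path(\B\cC;x,y),
\]
and $\kappa_\cC$ is $(n+1)$-full if and only if all of these are $n$-full. Both $\kappa'$ and $\lambda\kappa_{\cC(x,y)}$ are natural on the category of all weak $\omega$-categories with two chosen objects. On that category, the hom functor is represented by $E_m=(LD_{m+1},0,1)$, and $\Path(\B(LD_{m+1});0,1)$ is contractible. So the two maps are homotopic, by Lemma \ref{models}. The second is $n$-full by the induction hypothesis, Theorem \ref{loop} and (F2). By (F1), so is the first.
\end{proof}

The map $\cC\to\Pi\B\cC$ adjoint to $\kappa_\cC$ is only a map of globular sets. We now replace it by a span of strict functors.

\begin{lemma}\label{span}
There is a natural span of strict functors
\[
\cC\xleftarrow{\ q\ }R\cC\xrightarrow{\ r\ }\Pi\B\cC
\]
such that $q$ is a trivial fibration and the adjoint of $r$ is homotopic to $\kappa_\cC\|q\|$.
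\end{lemma}

\begin{proof}
An $n$-cell of $R\cC$ is an $n$-cell $c$ of $\cC$ together with a homotopy $\|D_n\|\times[0,1]\to\B\cC$ starting at $\kappa_\cC\|c\|$. Let $q$ return $c$, and let $r$ return the end of the homotopy. The homotopy extension property shows that $q$ is a trivial fibration. The homotopies attached to the cells assemble into the homotopy required in the statement. It remains to construct a natural $L$-algebra structure on $R\cC$ which $q$ and $r$ preserve.

Let $\Cyl(T)$ be the mapping cylinder of $\|T\|\to\|LT\|\xrightarrow{\kappa}\B(LT)$. It is contractible, and it contains $\B(LT)$ and the free end $\|T\|$. A globular map $T\to R\cC$ is a pair $(f,g)$, where $f:LT\to\cC$ is a strict functor and $g:\Cyl(T)\to\B\cC$ extends $\B f$.

Let $\Theta'$ be the category whose objects are the pasting schemes, and whose arrows $S\to T$ are the pairs $(\theta,m)$ in which $\theta:LS\to LT$ is a strict functor and $m:\Cyl(S)\to\Cyl(T)$ restricts to $\B\theta$ and to $\|\theta\|$. Globular maps give arrows of $\Theta'$. Given $\theta$, the map $m$ amounts to a homotopy on $\|S\|\times[0,1]$ with prescribed ends. So $S$ is the colimit of its cells in $\Theta'$, as it is in $\Theta_L$.

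The coglobular object $D_\bullet$ therefore has a coendomorphism operad in each of these two categories \cite[Proposition 7.2]{bat}. Let $P$ be the pullback of the operad of $\Theta'$ along the canonical morphism from $L$ to the operad of $\Theta_L$. Explicitly, an $n$-dimensional operation of $L$ of arity $T$ is an arrow $\theta:LD_n\to LT$. An operation of $P$ over it is a lift $(\theta,m)$ to $\Theta'$, together with compatible lifts of its iterated source and target operations. The operad $P$ acts naturally on $R\cC$ by $(f,g)\mapsto(f\theta,gm)$. Both $q$ and $r$ are equivariant with respect to $P\to L$.

The contraction of $L$ lifts to $P$. Indeed, take a pasting scheme $T$ of dimension at most $n$, and a parallel pair of $(n-1)$-dimensional operations of $P$ whose arity is the $(n-1)$-boundary of $T$. Let $\theta$ be the operation of arity $T$ that the contraction of $L$ assigns to their images. The required map $m:\Cyl(D_n)\to\Cyl(T)$ is prescribed by $\theta$ on $\B(LD_n)$ and on the free end, and by the given pair on $\|\partial D_n\|\times[0,1]$. These prescriptions are compatible. The rest of $\Cyl(D_n)$ is a single $(n+1)$-cell, and $\Cyl(T)$ is contractible, so $m$ exists.

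With these choices, $P\to L$ is a morphism of operads with contraction. Since $L$ is initial, this morphism has a section. Restricting the action of $P$ along the section gives the required structure.
\end{proof}

\begin{theorem}\label{hh}
The functor $\B$ takes equivalences of weak $\omega$-groupoids to weak homotopy equivalences, and $\Pi$ takes weak homotopy equivalences to equivalences. For weak $\omega$-groupoids $\cC$ and spaces $Y$, there are natural spans
\[
\cC\longleftarrow R\cC\longrightarrow\Pi\B\cC,\qquad \B\Pi Y\longleftarrow EY\longrightarrow Y
\]
of equivalences of weak $\omega$-groupoids and of weak homotopy equivalences, respectively. Hence $\B$ and $\Pi$ induce inverse equivalences between the homotopy categories, and also between the $\infty$-categorical localizations.
\end{theorem}

\begin{proof}
The assertion on $\B$ is Theorem \ref{inv}. The counit $\|\Pi Y\|\to Y$ is clearly full, so the assertion on $\Pi$ follows from (F2) and (F4).

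The first span is that of Lemma \ref{span}. Inverses and their witnessing cells lift along the trivial fibration $q$, so $R\cC$ is a weak $\omega$-groupoid, and $q$ is an equivalence. The adjoint of $r$ is full by Proposition \ref{full}, (F3) and (F1). So $r$ is an equivalence, by (F4).

The second span is in substance Cisinski's reconstruction of a homotopy type \cite{cis}; we give a proof in the present setting. Let $EY$ be the homotopy colimit of the spaces $\|T\|$ over $(T,f)\in\Theta_L/\Pi Y$. Collapsing each $\|T\|$ gives a weak homotopy equivalence $\alpha:EY\to\B\Pi Y$. The adjoints $\|T\|\to Y$ of the $f$ give a map $\beta:EY\to Y$.

The functors $E$ and $\B\Pi$, and the identity functor, take balls to weakly contractible spaces. By Lemma \ref{models}, there is a natural map $\varphi:\|\Pi Y\|\to EY$, the composite $\alpha\varphi$ is homotopic to $\kappa_{\Pi Y}$, and $\beta\varphi$ is homotopic to the counit. By Proposition \ref{full}, (F1) and (F2), both $\varphi$ and $\beta\varphi$ are full.

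Consider a commutative square formed by a map $s:\|\partial D_n\|\to EY$ and an extension $t:\|D_n\|\to Y$ of $\beta s$. Apply the fullness of $\varphi$ to the cells of $\partial D_n$ one at a time, using homotopy extension after each. This deforms the square into one in which $s=\varphi\|b\|$ for some $b:\partial D_n\to\Pi Y$. By the fullness of $\beta\varphi$, we may then deform $t$, relative to the boundary, into $\beta\varphi\|c\|$ for a filler $c$ of $b$. The resulting square has the diagonal $\varphi\|c\|$. As this holds for all $n\ge0$, the map $\beta$ is a weak homotopy equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ag} {\bf D Ara, L Guetta,} \emph{Lax functorialities of the comma construction for $\omega$-categories,} arXiv:2503.08832

\bibitem{am} {\bf D Ara, G Maltsiniotis,} \emph{Comparaison des nerfs $n$-cat\'egoriques,} Algebr. Geom. Topol. 22 (2022); arXiv:2010.00266

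\bibitem{bat} {\bf M A Batanin,} \emph{Monoidal globular categories as a natural environment for the theory of weak $n$-categories,} Adv. Math. 136 (1998) 39--103

\bibitem{ber} {\bf C Berger,} \emph{A cellular nerve for higher categories,} Adv. Math. 169 (2002) 118--175

\bibitem{bk} {\bf A K Bousfield, D M Kan,} \emph{Homotopy limits, completions and localizations,} Lecture Notes in Math. 304, Springer (1972)

\bibitem{bc} {\bf M Bullejos, A M Cegarra,} \emph{On the geometry of 2-categories and their classifying spaces,} $K$-Theory 29 (2003) 211--229

\bibitem{ccg} {\bf P Carrasco, A M Cegarra, A R Garz\'on,} \emph{Nerves and classifying spaces for bicategories,} Algebr. Geom. Topol. 10 (2010) 219--274

\bibitem{ccg2} {\bf P Carrasco, A M Cegarra, A R Garz\'on,} \emph{Classifying spaces for braided monoidal categories and lax diagrams of bicategories,} Adv. Math. 226 (2011) 419--483

\bibitem{ch} {\bf A M Cegarra, B A Heredia,} \emph{Geometric realizations of tricategories,} arXiv:1203.3664

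\bibitem{cis} {\bf D-C Cisinski,} \emph{Batanin higher groupoids and homotopy types,} Contemp. Math. 431, Amer. Math. Soc. (2007); arXiv:math/0604442

\bibitem{cf} {\bf T Cottrell, S Fujii,} \emph{Hom weak $\omega$-categories of a weak $\omega$-category,} Math. Structures Comput. Sci. 32 (2022); arXiv:2111.00439

\bibitem{ds} {\bf D Dugger, D I Spivak,} \emph{Rigidification of quasi-categories,} Algebr. Geom. Topol. 11 (2011) 225--261

\bibitem{erw} {\bf J Ebert, O Randal-Williams,} \emph{Semisimplicial spaces,} Algebr. Geom. Topol. 19 (2019) 2099--2150

\bibitem{fhm} {\bf S Fujii, K Hoshino, Y Maehara,} \emph{$\omega$-weak equivalences between weak $\omega$-categories,} arXiv:2406.13240

\bibitem{gar} {\bf R Garner,} \emph{Homomorphisms of higher categories,} Adv. Math. 224 (2010) 2269--2311

\bibitem{gp} {\bf A R Garz\'on, R P\'erez,} \emph{A homotopy colimit theorem for diagrams of braided monoidal categories,} arXiv:1103.4485

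\bibitem{lei} {\bf T Leinster,} \emph{Higher operads, higher categories,} London Math. Soc. Lecture Note Ser. 298, Cambridge Univ. Press (2004)

\bibitem{lou} {\bf F Loubaton,} \emph{The complicial model of $(\infty,\omega)$-categories,} arXiv:2207.08504

\bibitem{htt} {\bf J Lurie,} \emph{Higher topos theory,} Ann. of Math. Stud. 170, Princeton Univ. Press (2009)

\bibitem{mal} {\bf G Maltsiniotis,} \emph{La th\'eorie de l'homotopie de Grothendieck,} Ast\'erisque 301 (2005)

\bibitem{oai1} {\bf OpenAI,} \emph{Thomason model structures in every strict higher dimension,} preprint (September 2026), github.com/openai/math

\bibitem{oai2} {\bf OpenAI,} \emph{The Grothendieck homotopy hypothesis via elementary expansions,} preprint (September 2026), github.com/openai/math

\bibitem{qui} {\bf D Quillen,} \emph{Higher algebraic $K$-theory: I,} in Lecture Notes in Math. 341, Springer (1973)

\bibitem{seg} {\bf G Segal,} \emph{Categories and cohomology theories,} Topology 13 (1974) 293--312

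\bibitem{str} {\bf R Street,} \emph{The algebra of oriented simplexes,} J. Pure Appl. Algebra 49 (1987) 283--335

\bibitem{tho} {\bf R W Thomason,} \emph{Homotopy colimits in the category of small categories,} Math. Proc. Cambridge Philos. Soc. 85 (1979) 91--109

\end{thebibliography}
\end{document}
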